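\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\st}{\operatorname{st}}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\Ad}{\operatorname{Ad}}

\title{The coarse Novikov conjecture fails for uniformly contractible manifolds of bounded geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a complete, uniformly contractible Riemannian metric of bounded geometry on $\R^3$ whose Roe algebra has zero $K$-theory. Hence, in every dimension $n\ge3$, the Dirac operator of a uniformly contractible manifold of bounded geometry can have zero higher index. This cannot happen for $n\le2$. The same manifolds are not hyperspherical, which answers a question of Gromov in the negative.
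\end{abstract}

\section{Introduction}

Fu, Wang and Yu \cite{FWY} study a basic problem of index theory on noncompact manifolds: to show that the higher index of an elliptic operator is nonzero. The central case is the Dirac operator of a uniformly contractible manifold. We show that this index can vanish.

A complete Riemannian manifold $N$ has \emph{bounded geometry} if its injectivity radius is positive and its curvature tensor and all its covariant derivatives are bounded. It is \emph{uniformly contractible} if for every $r$ there is $r'$ such that each inclusion $B(x,r)\subset B(x,r')$ is null-homotopic. Universal covers of closed aspherical manifolds have both properties.

If $N$ has both properties, its coarse $K$-homology equals its locally finite $K$-homology \cite{HR}. This group is infinite cyclic, generated by the class of the Dirac operator $D_N$. So for these manifolds the coarse Novikov conjecture \cite{Roe,HR} reads as follows, where $C^*(N)$ is the Roe algebra.

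\medskip
\noindent\textbf{Conjecture A.} \emph{If $N^n$ is uniformly contractible and has bounded geometry, then the index of $D_N$ has infinite order in $K_n(C^*(N))$.}
\medskip

This is the case behind the standard applications to uniformly positive scalar curvature and to the zero-in-the-spectrum conjecture. It has a geometric counterpart. An oriented $N^n$ is \emph{hyperspherical} if, for every $\varepsilon>0$, there is an $\varepsilon$-Lipschitz map of nonzero degree from $N$ to the unit sphere $S^n$ that is constant outside a compact set.

\medskip
\noindent\textbf{Question B} (Gromov; see \cite{Gro} and \cite[Problem 1]{Dr})\textbf{.} \emph{Is every uniformly contractible manifold hyperspherical?}

\subsection*{Previous results}

Conjecture A holds if $N$ has finite asymptotic dimension \cite{Yu98}, or embeds coarsely in Hilbert space \cite{Yu00} or in a uniformly convex Banach space \cite{KY}. Equivariant versions under embedding hypotheses are proved in \cite{FWY,GWWY,Guo}. If $N$ is as in Conjecture A and embeds coarsely in Hilbert space, then $N$ is stably hyperspherical \cite{Dr}.

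In the negative direction, Yu \cite{Yu98} showed that coarse assembly need not be injective without bounded geometry. Dranishnikov, Ferry and Weinberger \cite{DFW} constructed uniformly contractible manifolds that violate integral forms of injectivity and of largeness. Their manifolds do not have bounded geometry. Higson, Lafforgue and Skandalis \cite{HLS} used expanders to disprove surjectivity of coarse assembly.

The strongest results are recent preprints of OpenAI. They disprove rational injectivity of reduced and maximal coarse assembly for certain coarse disjoint unions of finite graphs of bounded degree \cite{OA1,OA2}, and of reduced Baum--Connes assembly for a finitely generated group \cite{OA3}. They do not address Conjecture A. A uniformly contractible manifold has no coarse $K$-homology apart from its fundamental class, so embedding one of those examples in such a manifold does not by itself give a counterexample. To my knowledge, Conjecture A and Question B have remained open.

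\subsection*{New results}

\begin{theorem}\label{main}
There is a uniformly contractible Riemannian manifold $M$ of bounded geometry, diffeomorphic to $\R^3$, with the following properties.
\begin{enumerate}
\item[(a)] $K_0(C^*(M))=K_1(C^*(M))=0$. More generally, let a countable group $\Gamma$ act properly and isometrically on a proper metric space $Y$, and trivially on $M$. Then the equivariant Roe algebra satisfies $K_*(C^*(M\times Y)^\Gamma)=0$.
\item[(b)] There is $\varepsilon>0$ such that, for every proper metric space $Y$ and every $k$, each $\varepsilon$-Lipschitz map $M\times Y\to S^k$ that is constant outside a compact set is null-homotopic, by a homotopy that is constant outside a compact set.
\end{enumerate}
\end{theorem}

Taking $Y=\R^{n-3}$ gives the following.

\begin{corollary}
For every $n\ge3$ there is a uniformly contractible metric of bounded geometry on $\R^n$ whose Dirac and signature operators have zero higher index, and which is not hyperspherical. Thus Conjecture A is false, and Question B has a negative answer, in every dimension $n\ge3$.
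\end{corollary}

For Conjecture A the dimension is optimal. Geodesic planes have finite asymptotic dimension \cite{FP}, so the conjecture holds for $n\le2$ by \cite{Yu98}.

In the setting of \cite{FWY}, let $B$ be any closed aspherical spin manifold. Then $\pi_1B$ acts freely, properly and with bounded distortion on the uniformly contractible manifold $M\times\widetilde B$. By (a), the equivariant index of the Dirac operator is zero.

The theorem concerns the usual reduced Roe algebra. We make no claim about the maximal Roe algebra or about universal covers of closed aspherical manifolds.

\subsection*{Method and credit}

We arrange that every point of a net in $M$ can be spread, in steps of bounded size, over larger and larger expanders. Section~\ref{s:cone} shows that this implies (a) and (b). The ideas in that section have clear antecedents. Projections onto constant functions on expanders are used in \cite{HLS}. Transferring Roe algebras through the constant vectors of growing expanders, joined by twisted matchings, is the mechanism of \cite{OA1}. Averaging over expanders to show that a degree vanishes appears in \cite{BGLMPS}. We use no results from the 2026 preprints.

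The new difficulty is geometric. If one inserts expanders into a manifold, one must inflate the metric around them to keep it uniformly contractible. Inflation creates new points, which need expanders of their own. We resolve this with a single refinement step whose constants do not deteriorate under iteration (Section~\ref{s:step}). The step replaces a graph in $\R^3$ by a $27$-fold cover, keeps the edges of the cover short, inflates everything else, and adds a new net. Repeated covering turns each net point into an expander. It also unwinds short cycles, and this forces every ball into a tree-shaped $3$-cell of controlled size (Section~\ref{s:iter}).

\section{Expander cones}\label{s:cone}

Put $q=27$, and let $\Lambda_t$ be the kernel of $SL_2(\Z)\to SL_2(\Z/3^{t+1})$ for $t\ge0$. The group $\Lambda_0$ is free of rank $3$. Fix a basis, and let $X_t$ be the corresponding Cayley graph of $\Lambda_0/\Lambda_t$.

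Then $X_t$ is $6$-regular with $q^t$ vertices, $X_0$ is one vertex with three loops, and $X_{t+1}\to X_t$ is a $q$-sheeted covering. Since $\Lambda_0/\Lambda_1\cong(\Z/3)^3$, the graph $X_t$ is simple for $t\ge1$. Since $\bigcap_t\Lambda_t=1$, the girth of $X_t$ tends to infinity.

Let $Q_t$ be the lazy random walk operator on $X_t$, and $\Pi_t$ the projection onto constant functions. Selberg's theorem (see \cite[Chapter 4]{Lub}) gives $\theta<1$ with $\|Q_t-\Pi_t\|\le\theta$ for all $t$. Hence $\|Q_t^k-\Pi_t\|\le\theta^k$. Also, if a vector-valued function $f$ on $X_t$ has mean $\bar f$ and changes by at most $\delta$ along each edge, then
\begin{equation}\label{poincare}
q^{-t}\sum_{v}|f(v)-\bar f|^2\le c^2\delta^2,\qquad c=(1-\theta)^{-1/2}.
\end{equation}

A \emph{net} is a uniformly separated, coarsely dense subset.

\begin{definition}
An \emph{expander cone} with constant $\kappa$ on a net $Z$ is a family of sets $V_t(x)\subset Z$, for $x\in Z$ and $t\in\N=\{0,1,\dots\}$, such that:
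\begin{enumerate}
\item[(C1)] $V_0(x)=\{x\}$, and $V_t(x)$ is the image of an injective $\kappa$-Lipschitz map from the vertex set of $X_t$;
\item[(C2)] for all $x,y,t$, some bijection $V_t(x)\to V_t(y)$ moves each point at most $\kappa\,d(x,y)$;
\item[(C3)] for all $x,t$, some injection $V_t(x)\to V_{t+1}(x)$ moves each point at most $\kappa$;
\item[(C4)] $V_s(x)\cap V_t(y)=\emptyset$ whenever $1\le s<t$.
\end{enumerate}
\end{definition}

By (C1) and (C3), $V_t(x)$ lies within distance $r_t=\kappa(t+\operatorname{diam}X_t)$ of $x$. By this and (C4), a given point of a net in a complete manifold lies in $V_t(x)$ for only finitely many pairs $(x,t)$.

\begin{proposition}\label{cone}
Suppose that $M$ has bounded geometry and that a net $Z\subset M$ carries an expander cone. Then $M$ satisfies (a) and (b) of Theorem~\ref{main}.
\end{proposition}

\begin{proof}[Proof of (a)]
The equivariant Roe algebra is the norm closure of the invariant, locally compact, finite propagation operators on an ample equivariant module. Its $K$-theory is invariant under equivariant coarse equivalence. Moreover, conjugation by an equivariant isometry of finite propagation between two such modules induces an isomorphism on $K$-theory \cite[\S\S5.1--5.2]{WY}. So we may replace $M$ by $Z$.

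Let $\mathcal H$ be an ample equivariant $Y$-module. Let $A$ and $B$ be the equivariant Roe algebras of $Z\times Y$ on the modules
\[
\ell^2(Z)\otimes\mathcal H\qquad\text{and}\qquad \ell^2(Z)\otimes\ell^2(Z\times\N)\otimes\mathcal H.
\]
In the second module the middle factor is only a multiplicity space. Let $\xi_{x,t}\in\ell^2(Z)$ be the normalized indicator function of $V_t(x)$. Define isometries with mutually orthogonal ranges by
\[
W_t(\delta_x\otimes h)=\xi_{x,t}\otimes\delta_{(x,t)}\otimes h,
\]
and put
\[
\Phi(T)=\sum_{t\ge0}W_tTW_t^*,\qquad S=\sum_{t\ge0}W_{t+1}W_t^*.
\]
Both sums converge strongly, $\Phi$ is a $*$-homomorphism, and $S$ is a partial isometry.

We first show that $\Phi(A)\subset B$. Use (C1) to transport $Q_t$ and $\Pi_t$ to operators $Q_{x,t}$ and $\Pi_{x,t}$ on $\ell^2(V_t(x))$, extended by zero to $\ell^2(Z)$. Let $T=(T_{xy})$ be invariant and locally compact, with propagation at most $r$. Let $u_{x,y,t}$ be the partial isometry given by a bijection $V_t(y)\to V_t(x)$ as in (C2). Then $\Pi_{x,t}u_{x,y,t}=|\xi_{x,t}\rangle\langle\xi_{y,t}|$, so
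\[
\Phi(T)=\sum_t\sum_{d(x,y)\le r}\Pi_{x,t}u_{x,y,t}\otimes e_{(x,t),(y,t)}\otimes T_{xy}.
\]
As a matrix over $Z\times\N$, this has at most $n_r$ nonzero entries in each row and column, where $n_r$ bounds the size of $r$-balls in $Z$. Replacing each $\Pi_{x,t}$ by $Q_{x,t}^k$ therefore changes it by at most $n_r\theta^k\|T\|$ in norm.

The new operator is invariant. It has propagation at most $\kappa(k+r)$ in $Z$ and at most $r$ in $Y$. It is locally compact, because each $T_{xy}$ is locally compact on $Y$ and each point of $Z$ lies in $V_t(x)$ for only finitely many $(x,t)$. Hence $\Phi(T)\in B$.

Next, let $u_{x,t}$ be the partial isometry given by (C3). Then
\[
S=\sqrt q\,\sum_{x,t}\Pi_{x,t+1}u_{x,t}\otimes e_{(x,t+1),(x,t)}\otimes1 .
\]
The same replacement shows that $S$ is a norm limit of invariant finite propagation operators. So $S$ is a multiplier of $B$. Since $S^*S\,\Phi(T)=\Phi(T)$, the homomorphisms $\Phi$ and $\Ad_S\circ\Phi$ induce the same map on $K$-theory \cite[\S2.7]{WY}.

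Now $\Phi$ is the orthogonal sum of $\Ad_{W_0}$ and $\Ad_S\circ\Phi$. Hence $(\Ad_{W_0})_*=0$. But $W_0$ has propagation zero, so $(\Ad_{W_0})_*$ is an isomorphism. Thus $K_*(A)=0$.
\end{proof}

\begin{proof}[Proof of (b)]
Let $f:M\times Y\to S^k\subset\R^{k+1}$ be $\varepsilon$-Lipschitz and equal to $p$ outside a compact set $\Omega\times\Omega'$. Let $a_t(x,y)$ be the mean of $f(\cdot,y)$ over $V_t(x)$. By \eqref{poincare} and (C1)--(C3),
\begin{align*}
|a_t(x,y)|&\ge1-c\kappa\varepsilon,\\
|a_t(x,y)-a_t(x',y)|&\le\kappa\varepsilon\,d(x,x'),\\
|a_t(x,y)-a_{t+1}(x,y)|&\le(1+c\sqrt q)\kappa\varepsilon .
\end{align*}
For the last line, the image of the injection in (C3) is a fraction $1/q$ of $V_{t+1}(x)$. By Cauchy--Schwarz and \eqref{poincare}, the mean over this image is within $c\sqrt q\,\kappa\varepsilon$ of $a_{t+1}(x,y)$.

Fix a partition of unity $(\varphi_x)_{x\in Z}$ on $M$, with $\varphi_x$ supported in a ball of fixed radius about $x$. Put $f_t(w,y)=\sum_x\varphi_x(w)a_t(x,y)$. Then $|f_t|\ge1-O(\varepsilon)$, $|f_t-f_{t+1}|=O(\varepsilon)$ and $|f-f_0|=O(\varepsilon)$, with constants independent of $t$, $k$, $Y$ and $f$. For small $\varepsilon$, the linear homotopies joining consecutive terms of $f,f_0,f_1,\dots$ therefore avoid $0$.

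Each $f_t$ equals $p$ outside a compact set, since $V_t(x)$ lies within $r_t$ of $x$. Finally, $|f_t-p|\le2q^{-t}|Z\cap\Omega|<1$ for large $t$, so the linear homotopy from $f_t$ to $p$ also avoids $0$. Radial projection to $S^k$ gives the required null-homotopy.
\end{proof}

It remains to construct a uniformly contractible metric of bounded geometry on $\R^3$ with an expander cone.

\section{Covers of large girth}

Call a Riemannian metric on $\R^3$ \emph{tame} if it is complete, $|\sec|\le1$ and $\inj\ge20$. By volume comparison there is an integer $D$ such that, in any tame metric, a $1$-separated set has at most $D$ points in a closed ball of radius $3$. Put $\Delta=D+8$.

Graphs are countable, a loop contributes $2$ to the degree, and $E^0$ is the vertex set of $E$. We write $\st(v)$ for the union of the closed half-edges at $v$.

A \emph{marked graph} is a graph of degree at most $\Delta$ whose vertex set is partitioned into \emph{blocks}, such that the subgraph induced on each block is identified with some $X_i$. The other edges are called \emph{free}. We require that no two free edges have the same pair of endpoints.

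A \emph{marked cover} $\phi:F\to E$ is a $q$-sheeted covering that is identified with $X_{i+1}\to X_i$ over each block of type $X_i$. Then $F$ is a simple marked graph. Over each free edge, any bijection between the two fibres may be used. In particular, a marked cover of an induced subgraph that is a union of blocks extends to a marked cover of the whole graph.

\begin{lemma}\label{girth}
For every $r$ there is $k(r)\ge1$ such that every marked graph has a tower of $k(r)$ successive marked covers whose top graph has girth greater than $r$.
\end{lemma}

\begin{proof}
After a number of arbitrary marked covers depending only on $r$, the graph is simple and every block has girth greater than $r$. Covers never decrease girth. So suppose that the current graph $E$ has girth at least $s$, where $3\le s\le r$. It suffices to reach girth at least $s+1$ in a number of steps depending only on $s$.

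Each $s$-cycle of $E$ meets at most $s\Delta^s$ others. Colour the $s$-cycles with $s\Delta^s+1$ colours so that cycles of the same colour are disjoint. In any cover of $E$, an $s$-cycle maps isomorphically onto an $s$-cycle of $E$, and so inherits a colour. Distinct cycles of the same colour are still disjoint. Each contains a free edge, since it cannot lie in a block.

Now take one marked cover for each colour in turn. On each $s$-cycle of that colour select one free edge. Choose the bijections over the unselected free edges arbitrarily. Then choose the bijection over each selected edge so that the monodromy around its cycle has no fixed point. No $s$-cycle of that colour occurs in this cover or in any later one.
\end{proof}

\section{Inflating a metric around a graph}

An \emph{absolute} constant is one that does not depend on the graphs or metrics under consideration. We use three standard facts about complete manifolds of a fixed dimension.
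\begin{enumerate}
\item[(G1)] A two-sided curvature bound and a positive lower bound on the volumes of all unit balls give a positive lower bound on the injectivity radius \cite{CGT}.
\item[(G2)] Every tame metric is $2$-bi-Lipschitz to a metric of bounded geometry whose bounds are absolute. This follows from Shi's short-time Ricci flow estimates \cite{Shi} and (G1).
\item[(G3)] A sequence of pointed manifolds with uniformly bounded geometry has a subsequence converging smoothly, in the pointed sense, to a complete manifold of bounded geometry \cite{Ham}.
\end{enumerate}

\subsection*{Flat thickenings}

Fix distinct unit vectors $u_1,\dots,u_\Delta\in\R^3$. Fix $b\ge100$ so large that the rays $[b,\infty)u_i$ and $[0,\infty)u_j$ are at least $100$ apart for $i\ne j$.

Let $F$ be a simple marked graph. For a vertex $v$ of degree $d$, let $P_v$ be the union of the Euclidean ball $B(0,20)$ and the $d$ arms
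\[
\{su_i+y:\ 0\le s<2b,\ y\perp u_i,\ |y|<20\},\qquad 1\le i\le d,
\]
one for each edge at $v$. For an edge $e=vw$, let $P_e=(b,9b)\times\{y\in\R^2:|y|<20\}$. Glue the parts $b<s<2b$ of the corresponding arms of $P_v$ and $P_w$ to $P_e$ by
\[
su_i+y\mapsto(s,Ay),\qquad su_j+y\mapsto(10b-s,A'y),
\]
where $A$ and $A'$ are any linear isometries.

The result is a flat $3$-manifold $H$, called a \emph{flat thickening} of $F$. It contains $F$ as its core, with edges of length $10b$. Write $H_r$ for the open $r$-neighbourhood of $F$ in $H$. The $20$-neighbourhood of $\st(v)$ is isometric to the $20$-neighbourhood of the Euclidean star $\bigcup_{i\le d}[0,5b]u_i$.

For $C\ge1$, a \emph{$C$-realization} of $F$ is a flat thickening $H$ embedded as an open subset of $\R^3$, together with a complete metric $\bar g$ on $\R^3$ such that
\[
|\sec_{\bar g}|\le C,\qquad \inj_{\bar g}\ge1/C,\qquad \bar g\text{ is the flat metric of $H$ on }H_{10}.
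\]
Then $H_r$ is also the $\bar g$-neighbourhood of $F$ of radius $r$, for $r\le10$.

Let $\rho:\R^3\to[0,1]$ be the convolution, in the flat metric, of the indicator function of $H_{1/2}$ with a fixed radial mollifier of radius $1/4$. Thus $\rho=1$ on $F$ and $\rho=0$ outside $H_{3/4}$. Also $|\nabla\rho|,|\nabla^2\rho|\le\beta$ for an absolute constant $\beta\ge1$.

\begin{lemma}\label{inflate}
There is an absolute constant $R\ge100$, independent of $C$, such that for every $C$-realization the following metric is tame:
\begin{equation}\label{gprime}
g'=R^2(\rho+1/C)^{-2}\,\bar g .
\end{equation}
\end{lemma}

\begin{proof}
Put $w=\rho+1/C\le2$ and $\hat g=w^{-2}\bar g$. For $\bar g$-orthonormal vectors $e_1,e_2$,
\[
\sec_{\hat g}(e_1,e_2)=w^2\sec_{\bar g}(e_1,e_2)+w\bigl(\nabla^2w(e_1,e_1)+\nabla^2w(e_2,e_2)\bigr)-|\nabla w|^2 .
\]
The first term vanishes on $H_{10}$ and has absolute value at most $1/C$ elsewhere. So $|\sec_{\hat g}|\le1+4\beta+\beta^2$.

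On the $\bar g$-ball of radius $w(x)/2\beta$ about $x$ we have $\frac12w(x)\le w\le\frac32w(x)$. If $x\in H_1$, this ball is Euclidean. Otherwise its radius is at most $1/(2C)$, so its volume is at least half the Euclidean volume. In both cases it lies in the unit $\hat g$-ball about $x$, and its $\hat g$-volume has an absolute positive lower bound. By (G1), so does $\inj_{\hat g}$. Now rescale.
\end{proof}

Put $\ell=10bR$. In the metric \eqref{gprime}, every edge of $F$ has length at most $\ell$, whatever the value of $C$. This is what allows us to choose $C$ after $\ell$.

\begin{lemma}\label{embed}
There is an absolute constant $C\ge1$ with the following property. Let $g$ be tame, let $F$ be a simple marked graph, and let $\alpha:F\to\R^3$ be continuous. Suppose that each edge maps to a path of length at most $\ell$, and that each unit ball contains the images of at most $2qD$ vertices. Then $F$ has a $C$-realization such that
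\begin{enumerate}
\item[(i)] $\bar g$ is $C$-bi-Lipschitz to $g$;
\item[(ii)] for every $v\in F^0$, the $10$-neighbourhood of $\st(v)$ in $H$ lies within $g$-distance $1$ of $\alpha(\st(v))$.
\end{enumerate}
\end{lemma}

\begin{proof}
In this proof all bounds and $O$-constants are absolute, with one bound for each order of derivative. By (G2) we may replace $g$ by a metric with absolutely bounded geometry, provided we prove (ii) with $1/2$ in place of $1$. We choose three small absolute constants in the order $a\gg\delta\gg\lambda$. First take $a\le1/100$ so small that balls of radius $20a$ are convex and nearly Euclidean in normal coordinates.

\smallskip\noindent\emph{Step 1: uniform general position.}
Subdivide each half-edge into a bounded number of segments whose $\alpha$-images have length at most $a$. Call the vertices of the subdivision \emph{nodes}. Place each node, independently and uniformly at random, in the closed $a$-ball about its $\alpha$-image. Realize each segment as the minimizing geodesic between its nodes. Consider the following bad events:
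\begin{itemize}
\item two disjoint closed simplices of the subdivision (nodes or segments) have images at distance less than $\delta$;
\item two segments with a common node meet there at an angle less than $\delta$.
\end{itemize}

Each event has probability $O(\delta)$. For the first kind, fix the position of one simplex. Its $2\delta$-neighbourhood has volume $O(\delta^2)$. On the other simplex mark $O(1/\delta)$ equally spaced points, at most $\delta$ apart. As a function of the nearer endpoint $x$, a marked point is $C^1$-close to $(1-s)x+sy$ with $s\le\frac12$, so it has bounded probability density. The union bound gives $O(\delta)$. For the second kind, fix two of the three nodes. The third must then lie in a cone of volume $O(\delta^2)$.

Each nonempty event involves at most four nodes, whose $\alpha$-images lie in a common unit ball. A unit ball contains the $\alpha$-images of boundedly many nodes. So each nonempty event shares a node with boundedly many others. For $\delta$ small enough, the Lov\'asz local lemma \cite[Chapter 5]{AS} shows that any finite set of these events can be avoided. The events are open subsets of a compact product of balls, so all of them can be avoided. Fix such a placement.

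\smallskip\noindent\emph{Step 2: standard form at the nodes.}
The balls $B(p,\delta/4)$ about the nodes are disjoint. Each meets the graph in radial segments with $\delta$-separated directions. Using a cutoff in this ball, make $g$ Euclidean in normal coordinates on $B(p,\delta/8)$. This changes $g$ by a factor close to $1$ and keeps its geometry bounded.

Replace the radial segments $r\mapsto r\vartheta_i$ by curves $r\mapsto r\vartheta_i(r)$. Here $(\vartheta_1(r),\dots,\vartheta_d(r))$ is a smooth path of tuples of distinct unit vectors. It equals the original tuple for $r\ge\delta/8$. For $r\le\delta/16$ it equals $(u_1,\dots,u_d)$ if $p\in F^0$, and a fixed antipodal pair otherwise. The space of tuples of distinct points of $S^2$ is connected, and the $\delta$-separated tuples form a compact subset. So these paths can be chosen with bounded derivatives, and with the directions a definite distance apart.

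Each edge $e$ is now a smooth unit-speed arc $\gamma_e$ with bounded length and bounded derivatives. Each of its halves has length at least $\delta/2$. The separation bounds give an absolute $c_1>0$ such that
\begin{equation}\label{unif}
d_g(x,x')\ge c_1\min\{1,d_F(x,x')\}
\end{equation}
on the embedded graph, where $d_F$ is its path metric.

\smallskip\noindent\emph{Step 3: thickening.}
Choose a parallel orthonormal normal frame $\nu_1,\nu_2$ along each $\gamma_e$. Choose a diffeomorphism $\sigma_e$ from $[0,10b]$ onto the parameter interval of $\gamma_e$ that sends $5b$ to the middle node and satisfies
\[
\sigma_e'=\lambda\quad\text{on }[0,2b]\cup[5b-20,5b+20]\cup[8b,10b].
\]
Once $\lambda$ is fixed, $\sigma_e$ and its inverse can be taken to have bounded derivatives. On $P_v$ put $\iota(x)=\lambda x$, in the Euclidean coordinates at $v$. On $P_e$ put
\[
\iota(s,y)=\exp_{\gamma_e(\sigma_e(s))}\bigl(\lambda y_1\nu_1+\lambda y_2\nu_2\bigr).
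\]
Near its ends $\gamma_e$ is straight and its frame is constant. So the two formulas agree on the overlaps if the gluing isometries are those given by the frames. This defines a flat thickening $H$ and a map $\iota:H\to\R^3$.

For $\lambda$ small, $\iota$ is a local diffeomorphism, and it is injective. Indeed, each image point is within $20\lambda$ of its foot point on the graph. By \eqref{unif}, two points with the same image have foot points at distance $O(\lambda)$ along the graph. They therefore lie either over the Euclidean ball at one vertex, where $\iota$ is injective by the choice of $b$, or over a short piece of one arc, where the normal exponential map is injective. Fix such a $\lambda$. Then $\iota$ and $\iota^{-1}$ have bounded derivatives. The image of the $10$-neighbourhood of $\st(v)$ lies within $10a$ of $\alpha(\st(v))$, which gives (ii).

\smallskip\noindent\emph{Step 4: the metric.}
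Identify $H$ with $\iota(H)$, and let $g_H$ be its flat metric. Let $\chi$ be the mollified indicator function of $H_{15}$. Its support is a locally finite union of compact sets, so it extends smoothly by zero to $\R^3$. Put $\bar g=\chi g_H+(1-\chi)g$. This metric has bounded curvature and is bi-Lipschitz to $g$ with an absolute constant. Its injectivity radius is bounded below by (G1).
\end{proof}

From now on $C$ is the constant of Lemma~\ref{embed}.

\section{The refinement step}\label{s:step}

\begin{definition}
A \emph{scaffold} consists of a tame metric $g$, a marked graph $E$, a continuous map $\alpha:E\to\R^3$, and open sets $U_v\subset\R^3$ for $v\in E^0$, called \emph{cells}. Let $Z\subset E^0$ be the set of vertices that form blocks of type $X_0$. We require:
\begin{enumerate}
\item[(S1)] Each edge maps to a path of length at most $\ell$. Each unit ball contains the images of at most $2D$ vertices.
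\item[(S2)] Vertices in $Z$ have degree at most $\Delta-1$. The map $\alpha$ sends $Z$ bijectively onto a $1$-separated set containing $\alpha(E^0)$. We identify $Z$ with this set.
\item[(S3)] Each cell $U_v$ is homeomorphic to $\R^3$ and contains the $2$-neighbourhood of $\alpha(\st(v))$. Every set of diameter at most $1$ lies in a cell.
\end{enumerate}
The scaffold is \emph{$L$-bounded} if all cells have diameter at most $L$, and any $z,z'\in Z$ are joined in $E$ by a path with at most $L\,d_g(z,z')$ edges.
\end{definition}

In an $L$-bounded scaffold, every point is within distance $L$ of $Z$, by (S2) and (S3).

The \emph{Euclidean scaffold} is a $20$-bounded example. Take a maximal $1$-separated set $Z$ in Euclidean $\R^3$. Join distinct points at distance at most $3$ by straight edges, add three constant loops at each point, and put $U_z=B(z,10)$.

\begin{proposition}\label{step}
There is an absolute constant $L\ge20$ with the following property. Let $(g,E,\alpha,U)$ be a scaffold and $\phi:F\to E$ a marked cover. Then there is an $L$-bounded scaffold $(g',E',\alpha',U')$, with net $Z'$, such that:
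\begin{enumerate}
\item[(R1)] $g'$ is $L$-bi-Lipschitz to $g$.
\item[(R2)] The vertex set of $E'$ is $F^0\sqcup Z'$, and the marked subgraph induced on $F^0$ is $F$. The map $\alpha'$ is injective on $F^0$. Each $v\in\phi^{-1}(Z)$ is joined by an edge to the vertex $\alpha'(v)\in Z'$.
\item[(R3)] $U'_v\subset U_{\phi(v)}$ for $v\in F^0$. If $z\in Z'$ and $U'_z$ meets a cell $U'_v$, where $v$ is any vertex of $E'$, then $U'_z\cup U'_v$ lies in a single cell of the old scaffold.
\item[(R4)] Cells of distinct vertices of $F$ meet only if the vertices are adjacent. If a finite set $I\subset F^0$ induces a tree, then $\bigcup_{v\in I}U'_v$ is homeomorphic to $\R^3$.
\end{enumerate}
In particular, taking $v=z$ in (R3), every new cell lies in an old cell.
\end{proposition}

\begin{proof}
Apply Lemma~\ref{embed} to $\alpha\circ\phi$, and regard $F\subset H$ as subsets of $\R^3$. Define $g'$ by \eqref{gprime}. It is tame by Lemma~\ref{inflate}. The distances $\bar d$ and $d'$ of $\bar g$ and $g'$ satisfy
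\begin{equation}\label{compare}
50\,\bar d\le\tfrac R2\,\bar d\le d'\le RC\,\bar d .
\end{equation}
Together with Lemma~\ref{embed}(i), this gives (R1).

\smallskip\noindent\emph{The new graph and cells.}
For each edge $e$ of $F$, let $J_e$ be its middle segment of $\bar g$-length $20$. Let $\Xi$ be the union of the open $\bar g$-neighbourhoods of radius $2$ of the segments $J_e$. The closures of these neighbourhoods are disjoint copies of one Euclidean convex body. We keep the new net out of $\Xi$, so that a net cell near $F$ meets the cell of only one vertex of $F$.

The vertices of $F$ lie outside $\Xi$ and are $1$-separated for $d'$. Extend their set of positions to a maximal $1$-separated subset $Z'$ of $(\R^3\setminus\Xi,d')$. Form $E'$ from the abstract disjoint union $F\sqcup Z'$ by adding:
\begin{itemize}
\item three loops at each $z\in Z'$, making $z$ a block of type $X_0$;
\item an edge between any two distinct points of $Z'$ at $d'$-distance at most $3$;
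\item an edge from each $v\in\phi^{-1}(Z)$ to the vertex of $Z'$ at the same position.
\end{itemize}
Let $\alpha'$ be the inclusion on $F$ and on $Z'$. Let it map edges of the second kind to minimizing $g'$-geodesics, and be constant on the other added edges.

For $v\in F^0$, let $U'_v$ be the open $\bar g$-neighbourhood of radius $4$ of $\st(v)\subset F$. For $z\in Z'$, let $U'_z$ be the open $g'$-ball of radius $10$ about $z$. This ball is homeomorphic to $\R^3$ because $g'$ is tame.

\smallskip\noindent\emph{Conditions (S1), (S2) and (R2).}
A vertex of $Z'$ has degree at most $D+7=\Delta-1$. A vertex of $F$ gains an edge only if it lies over $Z$, in which case its degree in $F$ is at most $\Delta-1$. So $E'$ is a marked graph. All edges have $g'$-length at most $\ell$, and each point of $Z'$ is the image of at most two vertices. The remaining assertions hold by construction.

\smallskip\noindent\emph{Condition (R4).}
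The first assertion is clear in the flat model. For the second, cut the closure of $\bigcup_{v\in I}U'_v$ along the transverse discs at the midpoints of the edges of the tree. Each piece is a finite union of Euclidean convex bodies containing a common ball, so it is a closed $3$-ball. The pieces are glued along boundary discs in the pattern of a tree. Hence their union is a closed $3$-ball, whose interior is $\bigcup_{v\in I}U'_v$.

\smallskip\noindent\emph{Condition (S3).}
We have seen that the cells are homeomorphic to $\R^3$. They contain the required $2$-neighbourhoods, by \eqref{compare} for $v\in F^0$ and by definition for $z\in Z'$. Let $A$ be a nonempty set of $d'$-diameter at most $1$. If $A$ has a point outside $\Xi$, then $A\subset U'_z$ for some $z\in Z'$. Otherwise $A$ lies within $\bar d$-distance $3$ of a single point of $F$, so $A\subset U'_v$ for some $v\in F^0$.

\smallskip\noindent\emph{$L$-boundedness.}
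All cells have $d'$-diameter at most $RC(10b+8)$. Let $z\ne z'$ be in $Z'$, and join them by a minimizing $\bar g$-geodesic. It crosses $\Xi$ in straight chords. Replace each chord by a path in $\partial\Xi$ that is at most $c_2$ times as long, where $c_2$ depends only on the convex body. By \eqref{compare}, the result is a path in $\R^3\setminus\Xi$ of $g'$-length at most $2c_2C\,d'(z,z')$.

Divide this path into pieces of length at most $1$, and choose a point of $Z'$ within distance $1$ of each division point. Consecutive chosen points are equal or adjacent. This gives a path from $z$ to $z'$ in $E'$ with at most $(2c_2C+1)\,d'(z,z')$ edges.

\smallskip\noindent\emph{Condition (R3).}
By Lemma~\ref{embed}(ii) and (S3) for the old scaffold,
\begin{equation}\label{margin}
\text{the $g$-neighbourhood of radius $\tfrac12$ of $U'_v$ lies in $U_{\phi(v)}$}\qquad(v\in F^0).
\end{equation}
Let $z\in Z'$. By \eqref{compare}, $U'_z$ lies in the $\bar g$-ball of radius $1/5$ about $z$. There are two cases.

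If $z\notin H_1$, then $\rho=0$ on that ball. So $U'_z$ has $\bar g$-radius $10/(RC)$, and hence $g$-diameter at most $1/5$. Call such a cell \emph{tiny}.

If $z\in H_1$, choose $p\in F$ with $\bar d(z,p)<1$, say $p\in\st(v)$. Since $z\notin\Xi$, the point $p$ lies in no $J_e$. So $\bar d(p,\st(w))\ge10$ for every vertex $w\ne v$ of $F$. Thus $U'_z$ lies in $U'_v$ and meets no other $U'_w$ with $w\in F^0$.

Now consider two cells that meet, at least one of them indexed by $Z'$. If both are tiny, their union has $g$-diameter less than $1$, so it lies in an old cell by (S3). If exactly one is tiny, the other lies in some $U'_v$ with $v\in F^0$, and \eqref{margin} applies. If neither is tiny, the previous paragraph shows that both lie in the same $U'_v$ with $v\in F^0$. This proves (R3).
\end{proof}

\section{Iteration and proof of the theorem}\label{s:iter}

Put $T_0=0$ and $T_j=T_{j-1}+k(j)$, with $k(j)$ as in Lemma~\ref{girth}. Fix $h\ge1$. We construct $L$-bounded scaffolds $(g_t,E_t,\alpha_t,U^t)$, with nets $Z_t$ and distances $d_t$, for $t=T_h,T_h-1,\dots,0$.

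Start with the Euclidean scaffold at $t=T_h$. Obtain scaffold $t$ from scaffold $t+1$ by applying Proposition~\ref{step} to a marked cover $\phi_t:F_t\to E_{t+1}$. Thus $F_t\subset E_t$.

For $s\le t$, define $E_{s,t}\subset E_s$ by $E_{t,t}=E_t$ and $E_{s,t}=\phi_s^{-1}(E_{s+1,t})$. By (R2), $E_{s,t}$ is an induced subgraph of $E_s$ and a union of blocks. The map $E_{s,t}\to E_t$ is a composite of $t-s$ marked covers.

We choose the covers as follows. On reaching $t=T_j$, apply Lemma~\ref{girth} to $E_{T_j}$ with $r=j$. For the next $k(j)$ steps, take marked covers that extend the successive covers of the resulting tower. Then
\begin{equation}\label{window}
E_{T_{j-1},T_j}\text{ has girth greater than }j\qquad(1\le j\le h).
\end{equation}
The next two lemmas concern the final metric $g_0$. Their bounds do not depend on $h$.

\begin{lemma}\label{contract}
For every $r>0$ there are numbers $h(r)$ and $\omega(r)$ with the following property. If $h\ge h(r)$, then every $g_0$-ball of radius $r$ lies in an open set that is homeomorphic to $\R^3$ and has $g_0$-diameter at most $\omega(r)$.
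\end{lemma}

\begin{proof}
Let $A$ be such a ball. By (S1), $L$-boundedness and volume comparison, $A$ meets at most $m$ cells of scaffold $0$, where $m$ depends only on $r$. Assume that $h\ge2m$.

Let $\mu_t$ be the least number of cells of scaffold $t$ that cover $A$. Call a cover by $\mu_t$ such cells \emph{minimal}. By (R3), $\mu_t$ is non-increasing in $t$, and $1\le\mu_t\le m$. So $\mu_t$ has a constant value $\mu$ on one of the $m$ intervals $[T_{j-1},T_j]$ with $m\le j<2m$. Write this interval as $[s,T]$, and let $I\subset E_s^0$ index a minimal cover at time $s$.

We claim that $\bigcup_{v\in I}U^s_v$ is homeomorphic to $\R^3$. This is clear if $\mu=1$, so suppose that $\mu\ge2$.

For $s\le t<T$, no minimal cover at time $t$ contains a cell indexed by $Z_t$. Indeed, $A$ is connected, so such a cell would meet another member of the cover. By (R3) these two members lie in one cell of scaffold $t+1$, and each remaining member also lies in one. This would give $\mu_{t+1}<\mu_t$.

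Hence $I\subset F_s^0$. By (R3), $\phi_s(I)$ indexes a cover at time $s+1$ with at most $\mu$ members, which is therefore minimal. Repeating this argument up to time $T$ shows that $I$ lies in $E_{s,T}$.

Since $|I|\le m\le j$, \eqref{window} shows that the subgraph induced on $I$ has no cycle. This subgraph is connected by (R4), because $A$ is connected and meets every member of the cover. So it is a tree, and (R4) proves the claim.

The union is connected and consists of at most $m$ cells, so it has $g_s$-diameter at most $mL$. By (R1), its $g_0$-diameter is at most $mL^{s+1}\le mL^{T_{2m}}$.
\end{proof}

\begin{lemma}\label{finitecone}
There are sets $V_t(x)\subset Z_0$, for $x\in Z_0$ and $0\le t\le T_h$, that satisfy (C1)--(C4) in this range of $t$, for the distance $d_0$ and the constant $\kappa=4L^3\ell$.
\end{lemma}

\begin{proof}
For $v\in E_t^0$, let $\Sigma_t(v)\subset Z_0$ be the $\alpha_0$-image of the fibre of $E_{0,t}\to E_t$ over $v$. For $t\ge1$ we have $E_{0,t}\subset F_0$, so $\alpha_0$ is injective on the vertices of $E_{0,t}$. By path lifting and (S1), a path with $n$ edges from $v$ to $v'$ in $E_t$ gives a bijection $\Sigma_t(v)\to\Sigma_t(v')$ that moves each point a $d_0$-distance at most $n\ell$.

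Choose $z_t(x)\in Z_t$ with $d_t(x,z_t(x))\le L$, taking $z_0(x)=x$. Put $V_t(x)=\Sigma_t(z_t(x))$. The vertex $z_t(x)$ is a block of type $X_0$, so its fibre is a block of $E_0$ of type $X_t$. This gives (C1). Blocks of different types are disjoint, which gives (C4).

For (C2), let $x\ne y$ and put $d=d_0(x,y)\ge1$. Divide a minimizing $g_0$-geodesic from $x$ to $y$ into at most $2d$ pieces of length at most $1$. Each piece lies in a cell of scaffold $0$, and hence, by (R3), in a cell of scaffold $t$. So $d_t(x,y)\le2Ld$, and $d_t(z_t(x),z_t(y))\le4Ld$. Thus $z_t(x)$ and $z_t(y)$ are joined in $E_t$ by a path with at most $4L^2d$ edges.

For (C3), let $z=z_{t+1}(x)$ and choose $v\in\phi_t^{-1}(z)$. Then $\Sigma_t(v)\subset\Sigma_{t+1}(z)=V_{t+1}(x)$. Since $\alpha_t(v)\in U^t_v\subset U^{t+1}_z$, we have $d_{t+1}(\alpha_t(v),x)\le2L$. By (R1),
\[
d_t(\alpha_t(v),z_t(x))\le2L^2+L\le3L^2 .
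\]
By (R2), $v$ is adjacent to the vertex $\alpha_t(v)\in Z_t$. So $z_t(x)$ and $v$ are joined in $E_t$ by a path with at most $3L^3+1\le4L^3$ edges. The resulting bijection $V_t(x)\to\Sigma_t(v)$ is the required injection.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Carry out the construction for each $h$, and apply (G2) to the final metric $g_0$. We obtain manifolds $M_h$ with uniformly bounded geometry. Each has a $\frac12$-separated, $2L$-dense net $Z^h$. Lemmas~\ref{contract} and~\ref{finitecone} hold in $M_h$, with modified bounds that are still independent of $h$. Write $V^h_t(x)$ for the sets given by Lemma~\ref{finitecone}.

Choose base points. By (G3), a subsequence of the $M_h$ converges to a complete $3$-manifold $M$ of bounded geometry. Use the embeddings that define the convergence to identify larger and larger balls of $M_h$ with subsets of $M$. The distance functions then converge uniformly on compact sets.

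By Lemma~\ref{contract}, every $r$-ball of $M$ lies in an open $3$-cell whose diameter is bounded in terms of $r$. Hence $M$ is uniformly contractible. It is also an increasing union of open $3$-cells, so it is homeomorphic to $\R^3$ by Brown's theorem \cite{Br}. Smooth structures on $3$-manifolds are unique, so $M$ is diffeomorphic to $\R^3$.

After passing to a further subsequence, the nets $Z^h$ converge on compact sets to a $\frac12$-separated, $2L$-dense set $Z\subset M$. For each $x\in Z$, choose $x_h\in Z^h$ with $x_h\to x$. For fixed $t$ and large $h$, the set $V^h_t(x_h)$ consists of $q^t$ points, labelled by the vertices of $X_t$, within distance $r_t$ of $x_h$. By a diagonal argument we may assume that these labelled sets converge, for all $x$ and $t$, to sets $V_t(x)\subset Z$.

Each instance of (C1)--(C3) involves a choice among finitely many maps of labels and finitely many non-strict inequalities, so it passes to the limit. Injectivity in (C1) and disjointness in (C4) persist because distinct points of $Z^h$ are at least $\frac12$ apart. Thus $Z$ carries an expander cone, and Proposition~\ref{cone} gives (a) and (b).
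\end{proof}

\begin{thebibliography}{99}\small

\bibitem{AS} N. Alon and J. Spencer, \emph{The Probabilistic Method}, 4th ed., Wiley, 2016.

\bibitem{BGLMPS} B. M. Braga, C. Gartland, G. Lancien, P. Motakis, E. Perneck\'a and Th. Schlumprecht, Expanders prevent Property (H), arXiv:2609.22416.

\bibitem{Br} M. Brown, The monotone union of open $n$-cells is an open $n$-cell, \emph{Proc. Amer. Math. Soc.} 12 (1961), 812--814.

\bibitem{CGT} J. Cheeger, M. Gromov and M. Taylor, Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds, \emph{J. Differential Geom.} 17 (1982), 15--53.

\bibitem{Dr} A. Dranishnikov, On large scale properties of manifolds, arXiv:math/9912062.

\bibitem{DFW} A. Dranishnikov, S. Ferry and S. Weinberger, Large Riemannian manifolds which are flexible, \emph{Ann. of Math.} 157 (2003), 919--938.

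\bibitem{FWY} B. Fu, X. Wang and G. Yu, The equivariant coarse Novikov conjecture and coarse embedding, \emph{Comm. Math. Phys.} 380 (2020), 245--272.

\bibitem{FP} K. Fujiwara and P. Papasoglu, Asymptotic dimension of planes and planar graphs, \emph{Trans. Amer. Math. Soc.} 374 (2021), 8887--8901.

\bibitem{Gro} M. Gromov, Large Riemannian manifolds, in \emph{Curvature and Topology of Riemannian Manifolds}, Lecture Notes in Math. 1201, Springer, 1986, 108--121.

\bibitem{Guo} L. Guo, A groupoid approach to the equivariant coarse Baum--Connes conjecture, arXiv:2604.25595.

\bibitem{GWWY} L. Guo, Q. Wang, J. Wu and G. Yu, Hilbert--Hadamard spaces and the equivariant coarse Novikov conjecture, arXiv:2411.18538.

\bibitem{Ham} R. Hamilton, A compactness property for solutions of the Ricci flow, \emph{Amer. J. Math.} 117 (1995), 545--572.

\bibitem{HLS} N. Higson, V. Lafforgue and G. Skandalis, Counterexamples to the Baum--Connes conjecture, \emph{Geom. Funct. Anal.} 12 (2002), 330--354.

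\bibitem{HR} N. Higson and J. Roe, On the coarse Baum--Connes conjecture, in \emph{Novikov Conjectures, Index Theorems and Rigidity}, Vol.~2, Cambridge Univ. Press, 1995, 227--254.

\bibitem{KY} G. Kasparov and G. Yu, The coarse geometric Novikov conjecture and uniform convexity, \emph{Adv. Math.} 206 (2006), 1--56.

\bibitem{Lub} A. Lubotzky, \emph{Discrete Groups, Expanding Graphs and Invariant Measures}, Birkh\"auser, 1994.

\bibitem{OA1} OpenAI, A counterexample to the coarse Novikov conjecture, preprint, 23 September 2026, github.com/openai/math.

\bibitem{OA2} OpenAI, Failure of rational injectivity for maximal coarse assembly, preprint, 5 October 2026, github.com/openai/math.

\bibitem{OA3} OpenAI, A torsion-free counterexample to reduced Baum--Connes injectivity, preprint, 23 September 2026, github.com/openai/math.

\bibitem{Roe} J. Roe, Coarse cohomology and index theory on complete Riemannian manifolds, \emph{Mem. Amer. Math. Soc.} 104 (1993), no.~497.

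\bibitem{Shi} W.-X. Shi, Deforming the metric on complete Riemannian manifolds, \emph{J. Differential Geom.} 30 (1989), 223--301.

\bibitem{WY} R. Willett and G. Yu, \emph{Higher Index Theory}, Cambridge Univ. Press, 2020.

\bibitem{Yu98} G. Yu, The Novikov conjecture for groups with finite asymptotic dimension, \emph{Ann. of Math.} 147 (1998), 325--355.

\bibitem{Yu00} G. Yu, The coarse Baum--Connes conjecture for spaces which admit a uniform embedding into Hilbert space, \emph{Invent. Math.} 139 (2000), 201--240.

\end{thebibliography}
\end{document}
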